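\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\BZ}{\mathcal{B}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\title{Permanent Kapitza Crystals and Bounded Heating\\ of Strongly Driven Trapped Atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sign-changing modulation of an optical lattice is predicted to hold atoms at the maxima of the time-averaged potential and so form a Kapitza crystal. We prove three results on this and related driven systems, each valid for unlimited times. First, an atom in a smooth time-periodic lattice absorbs only a bounded amount of energy, in any dimension and at every drive amplitude and frequency. Second, the same holds for any finite number of smoothly interacting atoms in a periodic box, at every amplitude and almost every frequency. In both cases the Floquet spectrum is pure point for almost every parameter value. Third, the Kapitza crystal is permanent: at every high frequency $\omega$, the probability of having left a Kapitza band is $O(\omega^{-2})$ uniformly in time, and this order is optimal.
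\end{abstract}

\section{Introduction}

Periodic driving can give ultracold atoms states that have no static counterpart, but it also supplies energy. An atom in an optical lattice has infinitely many bands, and multiphoton resonances connect them. Any driven state therefore raises the question of whether it is a true steady state or a long transient.

Rajagopal \emph{et al.}~\cite{source} proposed a simple state of this kind. Under sign-changing amplitude modulation, atoms should be stable at both the minima and the maxima of the time-averaged lattice, forming a ``Kapitza crystal'' with half the original spacing. Their evidence was the analogy with an inverted pendulum and numerical integration of the one-body Schr\"odinger equation over finite times. This left open the lifetime of the crystal, the fate of atoms in the unstable parts of the stability diagram, and the effect of interactions.

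Here we call a property \emph{permanent} if it holds at all times, with constants independent of the elapsed time. We establish three such properties, in the full continuum model with no truncation of bands:
\begin{enumerate}
\item Bounded energy in driven lattices, at every amplitude and frequency.
\item Bounded energy of finite interacting samples, at almost every frequency.
\item Stability of the Kapitza crystal, at every sufficiently high frequency.
\end{enumerate}
All three rest on one mechanism. Momentum spreads more slowly than any power of time, so a large momentum transfer needs a very accurate resonance between two distant regions of momentum space. The quasienergies of these regions move at different rates when the quasimomentum or the drive period is varied, so such resonances are rare.

\section{Momentum localization in driven lattices}
\label{sec:lattice}

We begin with a single atom in an infinite lattice. After reviewing what is known, we state the localization theorem and derive it from three lemmas, which the later sections also use.

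\subsection{Scientific motivation: heating at strong drive}

The quasienergy bands of a continuum lattice are broken by a dense set of avoided crossings~\cite{hkk}. In tilted lattices these crossings lead to the escape of atoms~\cite{diermann}. Without a tilt, Singh \emph{et al.}~\cite{singh} observed that noninteracting atoms under sign-changing modulation stay in a limited number of bands for thousands of cycles. They attributed this to the growth of kinetic energy splittings with band index.

The rigorous results fall into two groups. The first allows large potentials but does not bound the energy. Howland excluded absolutely continuous Floquet spectrum when the level spacings grow, and obtained point spectrum after randomizing the levels~\cite{howland}. Bourgain showed that on a torus the momentum moments grow more slowly than any power of time, and gave examples in which they do grow~\cite{bourgain1,bourgain2}. Refinements include logarithmic bounds and more general geometries and potentials~\cite{wanglog,delort,berti,wuxue}.

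The second group gives stability for all times, but perturbatively. KAM methods need weak coupling and nonresonant frequencies~\cite{bellissard,duclos,bambusi,eliasson}. Wang bounded the moments on the circle at integer frequency, under a spectral condition that she verified for small potentials~\cite{wangbdd}. Sagiv and Weinstein describe the nature of the spectrum beyond such cases as an open problem~\cite{sagiv}. Shi and Wen recently proved localization at all couplings for a different system, a nearest-neighbor model derived from the kicked rotor~\cite{shiwen}. To our knowledge, no earlier result bounds the energy for all times in a smooth lattice driven with arbitrary strength.

\subsection{Driven lattices at arbitrary amplitude}

In units with $\hbar=2m=1$, consider
\begin{equation}
H(t)=p^2+V(x,\omega t),\qquad x\in\mathbb{R}^D .
\label{eq:H}
\end{equation}
The potential $V$ is real, infinitely differentiable, lattice-periodic in $x$ and $2\pi$-periodic in its second argument. Its size is unrestricted. Let $\Gamma$ be the reciprocal lattice and $\BZ$ the Brillouin zone, with the measure $dq$ normalized to one.

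The quasimomentum $q$ is conserved. At fixed $q$ we use the orthonormal plane waves $e_n$, $n\in\Gamma$, with momentum $n+q$ and kinetic energy $E_n=|n+q|^2$. With $\tau=\omega t$ and $h=1/\omega$, the evolution $U(\tau,\sigma)$ on $\ell^2(\Gamma)$ is generated by
\begin{equation}
\cH(\tau)=hE+W(\tau),\qquad E=\mathrm{diag}(E_n),\qquad W=hV .
\label{eq:fiber}
\end{equation}
The matrix $W$ does not depend on $q$. The Floquet operator is $F=U(2\pi,0)$, and $P_X$ projects onto the plane waves with $n\in X$. We study the largest amplitude that a transition ever reaches,
\begin{equation}
a_{nn'}=a_{n'n}=\sup_{\tau,\sigma\in\mathbb{R}}|\langle e_n,U(\tau,\sigma)e_{n'}\rangle|\le1 .
\end{equation}
Throughout, $k$ is an arbitrary positive integer, and constants $C,C_k$ may change from line to line.

\begin{theorem}\label{th:lattice}
For every $D$, $V$ and $\omega>0$ there are constants $C_k$ such that, for all $n,n'$,
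\begin{equation}
\int_\BZ a_{nn'}\,dq\le C_k(1+|n-n'|)^{-k}.
\label{eq:loc}
\end{equation}
For each $s>0$ there is a function $G_s(q)$, all of whose powers are integrable, such that
\begin{equation}
\sup_{\tau,\sigma}\big\||p|^sU(\tau,\sigma)\psi\big\|\le 2^s\big\||p|^s\psi\big\|+G_s\|\psi\| .
\label{eq:moments}
\end{equation}
For almost every $q$, the operator $F$ has pure point spectrum.
\end{theorem}

A normalized wave packet in the infinite lattice has Bloch components $\psi_q$ with $\int\|\psi_q\|^2dq=1$. Suppose its quasimomentum density $\|\psi_q\|^2$ is at most $\mu$. Such a bound holds for Wannier states and for packets of finite extent. Integrating Eq.~\eqref{eq:moments} gives
\begin{equation}
\sup_t\big\||p|^s\psi(t)\big\|\le2^s\big\||p|^s\psi(0)\big\|+\Big(\mu\int_\BZ G_s^2\,dq\Big)^{1/2}.
\label{eq:packet}
\end{equation}
For $s=1$ this is a permanent bound on the kinetic energy, with no exceptional frequencies. It applies at every point of the stability diagram of Ref.~\cite{source}, including the unstable regions.

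\subsection{Deriving the localization bound}

The first lemma is Bourgain's clustering lemma~\cite{bourgain2}, extended to general lattices in Ref.~\cite{berti}. We include a proof because we need uniformity in $q$.

\begin{lemma}\label{lem:cluster}
For $L\ge2$, call $n,n'\in\Gamma$ linked if $|n-n'|\le L$ and $|E_n-E_{n'}|\le L$. Every connected cluster has diameter at most $L^c$, where $c$ depends only on $\Gamma$.
\end{lemma}

\begin{proof}
A chain is a sequence of distinct points in which consecutive points are linked. Its rank is the dimension of the span of its differences. We show by induction that a chain of rank at most $d$ has at most $L^{c_d}$ points. Then $c=c_D+1$ works. A chain of rank zero is a single point.

Let $\ell=\lfloor L^{c_{d-1}}\rfloor+1$, and take a chain of rank $d$ with at least $\ell$ points. Let $G$ be the span of its differences. By induction, any $\ell$ consecutive points already have rank $d$. So for each point $n$ of the chain, $G$ has a basis $l_i=n_i-n$ with each $n_i$ within $\ell$ steps of $n$. We have $|l_i|\le\ell L$ and
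\[
|(n+q)\cdot l_i|=\tfrac12\big|E_{n_i}-E_n-|l_i|^2\big|\le(\ell L)^2 .
\]
The Gram determinant of independent vectors of $\mathbb{Z}^D$ is a positive integer. Since $\Gamma$ is a fixed linear image of $\mathbb{Z}^D$, the Gram determinant of the $l_i$ is bounded below by a positive constant. By Cramer's rule, the projection of $n+q$ onto $G$ has length at most $C(\ell L)^{d+1}$.

All differences lie in $G$, so the chain has diameter at most $2C(\ell L)^{d+1}$. It therefore has at most $L^{c_d}$ points for a suitable $c_d$, because $L\ge2$ lets us absorb constants into the exponent.
\end{proof}

For a time-dependent matrix $Q$ and an integer $s\ge0$, define
\[
\|Q\|_s=\sum_{l\in\Gamma}(1+|l|)^s\max_{j\le s}\,\sup_{\tau,n}|\partial_\tau^jQ_{n+l,n}(\tau)| .
\]
These norms dominate the operator norm. They satisfy $\|QQ'\|_s\le2^s\|Q\|_s\|Q'\|_s$ and $\|\partial_\tau Q\|_s\le\|Q\|_{s+1}$. The part of $Q$ with $|l|>L$ has $s$-norm at most $L^{-k}\|Q\|_{s+k}$. All the norms of $W$ are finite because $V$ is smooth.

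The next lemma is a uniform form of Bourgain's slow-growth bound. Its proof follows the normal-form method of Refs.~\cite{howland,delort}.

\begin{lemma}\label{lem:slow}
Let $\cH=hE+W(\tau)$ act on $\ell^2$ of any subset of $\Gamma$, with $W$ Hermitian and all $\|W\|_s$ finite. Put $\nu=2c+2$. If the sets $X,X'$ are at distance at least $r\ge\max(1,h^{-\nu})$, then
\begin{equation}
\|P_{X'}U(\tau,\sigma)P_X\|\le C_k(1+|\tau-\sigma|)\,r^{-k}.
\label{eq:slow}
\end{equation}
The constant depends only on $k$, $\Gamma$ and upper bounds for the norms $\|W\|_s$.
\end{lemma}

\begin{proof}
Put $L=r^{1/\nu}$, so that $hL\ge1$. We may assume $L\ge2$, since otherwise $r$ is bounded. Apply Lemma~\ref{lem:cluster} with $L^2$ in place of $L$. The clusters have diameter at most $L^{2c}\le r/4$. Points of different clusters satisfy $|n-n'|>L$ or $h|E_n-E_{n'}|>L$.

Suppose that the Hamiltonian has the form $hE+Z+R$, where $Z$ does not couple different clusters, $\|Z\|_s\le C$, and $\|R\|_s\le CL^{-j}$ for every $s$. Here $C$ may depend on $j$ and $s$. This holds for $j=0$ with $Z=0$ and $R=W$.

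Split $R=R_1+R_2+R_3$. The part $R_1$ contains the entries within clusters, $R_2$ the other entries with $|n-n'|>L$, and $R_3$ the rest. On the entries of $R_3$ define
\[
S_{nn'}=\frac{(R_3)_{nn'}}{h(E_n-E_{n'})},
\]
and let $S$ vanish elsewhere. Then $S$ is anti-Hermitian and $[S,hE]=-R_3$. Both $S$ and $R_2$ are $O(L^{-j-1})$ in every norm. The unitary change of frame $\psi\mapsto e^S\psi$ gives the Hamiltonian $hE+(Z+R_1)+R'$, where
\begin{align*}
R'={}&R_2+\big[e^S(Z+R)e^{-S}-(Z+R)\big]\\
&+\int_0^1\big(R_3-e^{uS}R_3e^{-uS}\big)\,du+i(\partial_\tau e^S)e^{-S}.
\end{align*}
Each term is $O(L^{-j-1})$ in every norm, so the same form holds with $j+1$.

After $j\ge\nu k$ steps, Duhamel's formula gives
\[
U(\tau,\sigma)=Y(\tau)^{-1}U_{\rm cl}(\tau,\sigma)Y(\sigma)+O(|\tau-\sigma|\,r^{-k}).
\]
Here $U_{\rm cl}$ is unitary and preserves each cluster, and $\|Y^{\pm1}\|_s\le C$ for every $s$. Dropping the entries of $Y^{\pm1}$ with $|n-n'|>r/4$ costs $O(r^{-k})$. The remaining product changes the momentum by at most $3r/4$, so it does not connect $X$ to $X'$.
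\end{proof}

The third lemma removes the factor that grows with time. It adapts an idea from the theory of disordered systems, where a Wegner estimate~\cite{wegner} excludes resonances between two distant boxes~\cite{dreifus}, and slow transport then implies localization~\cite{germinet}. Here there is no disorder, and a single physical parameter $\lambda$ takes its place.

\begin{lemma}\label{lem:two}
Let $\cH(\tau)$ depend polynomially on $\lambda$ in a bounded interval $J$. Let $\Lambda\ni n$ and $\Lambda'\ni n'$ be finite sets independent of $\lambda$. Assume the following for all $\lambda,\tau,\sigma$.
\begin{enumerate}
\item[(a)] $\|P_\Lambda W(\tau)(1-P_\Lambda)U(\tau,\sigma)e_n\|\le\varepsilon(1+|\tau-\sigma|)^2$, and likewise for $n',\Lambda'$.
\item[(b)] $0<v\le\langle u,\partial_\lambda\cH\,u\rangle-\langle u',\partial_\lambda\cH\,u'\rangle\le v'$ for all unit vectors $u,u'$ supported in $\Lambda,\Lambda'$ respectively.
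\end{enumerate}
Then, with an absolute constant $C$,
\begin{equation}
\int_Ja_{nn'}\,d\lambda\le C\varepsilon^{1/8}\Big[|J|+|\Lambda||\Lambda'|\,\frac{1+v'|J|}{v}\Big].
\label{eq:two}
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\varepsilon\le1$. Let $U_\Lambda$ be generated by $P_\Lambda\cH P_\Lambda$ on $\ell^2(\Lambda)$, and put $F_\Lambda=U_\Lambda(2\pi,0)$. We have
\[
\partial_\tau\langle U_\Lambda e_n,Ue_n\rangle=-i\langle U_\Lambda e_n,P_\Lambda W(1-P_\Lambda)Ue_n\rangle .
\]
Both vectors are normalized, so (a) gives
\begin{equation}
\|(U-U_\Lambda)(\tau,\sigma)e_n\|\le\varepsilon^{1/2}(1+|\tau-\sigma|)^2 .
\label{eq:trunc}
\end{equation}
The same holds for $n',\Lambda'$. Put $\delta=\varepsilon^{1/8}$. Call $\lambda$ resonant if some eigenphase of $F_\Lambda$ lies within $\delta$ of an eigenphase of $F_{\Lambda'}$, modulo $2\pi$.

\emph{Nonresonant values.} Choose a smooth function $g$ on the unit circle that equals $1$ on the spectrum of $F_\Lambda$ and $0$ on the spectrum of $F_{\Lambda'}$. We can take $0\le g\le1$, with third derivative at most $C\delta^{-3}$. By the Cauchy--Schwarz and Parseval relations, its Fourier coefficients obey $\sum_j(1+|j|)^2|g_j|\le C\delta^{-3}$.

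For $\sigma\in[0,2\pi]$ let $u_\sigma=U(0,\sigma)e_n$ and $u'_\sigma=U(0,\sigma)e_{n'}$. Periodicity gives $F^ju_\sigma=U(2\pi j,\sigma)e_n$ for all integers $j$. Inserting Eq.~\eqref{eq:trunc} into $g(F)=\sum_jg_jF^j$, we find
\[
g(F)u_\sigma=g(F_\Lambda)U_\Lambda(0,\sigma)e_n+O(\varepsilon^{1/2}\delta^{-3})=u_\sigma+O(\delta).
\]
In the same way, $g(F)u'_\sigma=O(\delta)$.

Every amplitude $\langle e_n,U(\tau,\sigma)e_{n'}\rangle$ equals $\langle u_{\tau'},F^ju'_{\sigma'}\rangle$ for some $j$ and some $\tau',\sigma'\in[0,2\pi]$. Since $g(F)$ is Hermitian and commutes with $F$,
\[
\langle u_{\tau'},F^ju'_{\sigma'}\rangle=\langle(1-g(F))u_{\tau'},F^ju'_{\sigma'}\rangle+\langle u_{\tau'},F^jg(F)u'_{\sigma'}\rangle=O(\delta),
\]
uniformly in $j$. Thus $a_{nn'}\le C\delta$.

\emph{Resonant values.} A real-analytic family of unitary matrices has analytic eigenvalues and eigenvectors~\cite{kato}. Let $e^{-i\theta(\lambda)}$ be an eigenvalue of $F_\Lambda$ with normalized eigenvector $u$, and put $u(\tau)=U_\Lambda(\tau,0)u$. First-order perturbation theory gives
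\[
\frac{d\theta}{d\lambda}=\int_0^{2\pi}\langle u(\tau),\partial_\lambda\cH(\tau)\,u(\tau)\rangle\,d\tau .
\]
By (b), the difference between an eigenphase of $F_\Lambda$ and one of $F_{\Lambda'}$ has slope between $2\pi v$ and $2\pi v'$. It is within $\delta$ of $2\pi\mathbb{Z}$ on at most $2+v'|J|$ intervals, each of length at most $\delta/(\pi v)$. There are $|\Lambda||\Lambda'|$ such differences. Using $a_{nn'}\le1$ on these intervals proves Eq.~\eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lattice}]
Let $\rho=|n-n'|\ge4\max(1,h^{-\nu})$, and let $\Lambda,\Lambda'$ be the balls of radius $\rho/4$ about $n,n'$ in $\Gamma$. Lemma~\ref{lem:slow} gives (a) with $\varepsilon=C_k\rho^{-k}$.

Slice the Brillouin zone into segments $q=q_\perp+\lambda\mathbf{e}$, where $\mathbf{e}=(n-n')/\rho$. Then $\partial_\lambda\cH$ is diagonal, with entry $2h\,\mathbf{e}\cdot(m+q)$ at site $m$. So (b) holds with $v=h\rho$ and $v'=3h\rho$. Since $h\rho\ge1$, the bracket in Eq.~\eqref{eq:two} is at most $C\rho^{2D}$. Integrating over $q_\perp$ and renaming $k$, we obtain
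\begin{equation}
\int_\BZ a_{nn'}\,dq\le C_k|n-n'|^{-k}\qquad\text{if }|n-n'|\ge4\max(1,\omega^\nu).
\label{eq:uniform}
\end{equation}
This constant depends on the drive only through upper bounds for the norms $\|W\|_s$. For smaller separations we use $a_{nn'}\le1$, and Eq.~\eqref{eq:loc} follows.

Next put $\Delta_\kappa=\sup_{\tau,\sigma}\|1_{|p|>\kappa}U(\tau,\sigma)1_{|p|\le\kappa/2}\|$. This is at most $1$, and at most the sum of the corresponding $a_{nn'}$. By Eq.~\eqref{eq:loc}, the integral over $q$ of any power $\Delta_\kappa^j$, $j\ge1$, decays faster than every power of $\kappa$. We also have
\[
\|1_{|p|>\kappa}U\psi\|\le\|1_{|p|>\kappa/2}\psi\|+\Delta_\kappa\|\psi\|,\qquad
\big\||p|^s\psi\big\|^2=2s\int_0^\infty\kappa^{2s-1}\|1_{|p|>\kappa}\psi\|^2d\kappa .
\]
Minkowski's inequality gives Eq.~\eqref{eq:moments} with $G_s^2=2s\int_0^\infty\kappa^{2s-1}\Delta_\kappa^2\,d\kappa$. It also shows that all powers of $G_s$ are integrable.

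Finally, suppose $G_1(q)<\infty$. A state of finite kinetic energy then has an orbit $\{F^j\psi\}$ of bounded kinetic energy, which is precompact in $\ell^2(\Gamma)$. A vector with precompact orbit lies in the closed span of the eigenvectors of $F$~\cite{enss}. Such states are dense, so the spectrum is pure point.
\end{proof}

\section{Bounded heating of interacting atoms}
\label{sec:int}

Identical atoms share one boundary condition, so their quasimomenta cannot be varied independently. In this section the drive period serves as the parameter instead.

\subsection{Scientific motivation: interactions and energy absorption}

Generic interacting Floquet systems are expected to approach infinite temperature~\cite{dalessio}. For spin and fermion lattice models, the known bounds postpone this heating for a time exponential in the frequency~\cite{mori,abanin}. Those bounds assume a bounded local energy, which atoms in the continuum do not have. Even for two atoms, infinite temperature would mean infinite energy, and one can ask whether interactions allow the energy to grow without limit.

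\subsection{Finite interacting samples}

Take $\mathcal{N}$ atoms in a $d$-dimensional periodic box, with
\begin{equation}
H(t)=\sum_i\big[p_i^2+V_1(x_i,\omega t)\big]+\sum_{i<j}V_2(x_i-x_j).
\label{eq:many}
\end{equation}
The potentials $V_1$ and $V_2$ are smooth, periodic on the box and of any strength. This is Eq.~\eqref{eq:H} with $D=\mathcal{N}d$ at the single quasimomentum $q=0$. Bose or Fermi statistics only selects an invariant subspace. The drive may be amplitude modulation, shaking, or the phasonic modulation of Ref.~\cite{source} applied to a periodic approximant of a quasicrystal.

\begin{theorem}\label{th:int}
Fix $D$, $V$ and $q$. For every compact interval $I\subset(0,\infty)$ there are constants $C_k$ such that, for all $n,n'$,
\begin{equation}
\int_Ia_{nn'}\,d\omega\le C_k\big(1+\big||n+q|-|n'+q|\big|\big)^{-k}.
\label{eq:locfreq}
\end{equation}
Equation~\eqref{eq:moments} holds with a function $G_s(\omega)$, all of whose powers are integrable on $I$. For almost every $\omega>0$, the operator $F$ has pure point spectrum.
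\end{theorem}

For almost every frequency, then, the system~\eqref{eq:many} has permanently bounded energy whenever its initial energy is finite. Pure point spectrum also makes the long-time average of the stroboscopic return probability strictly positive. For noninteracting atoms, this average is the inverse participation ratio measured in Ref.~\cite{singh}. The constants depend on $\mathcal{N}$ and on the box, so the theorem does not exclude heating in the thermodynamic limit.

\subsection{Deriving the frequency-averaged bound}

\begin{proof}[Proof of Theorem~\ref{th:int}]
Take $\lambda=h$, so that $\partial_\lambda\cH=E+V$. The measures $dh$ and $d\omega$ are comparable on $I$. By symmetry we may suppose that $\rho=|n+q|-|n'+q|>0$. We may also suppose that $\rho$ exceeds any fixed constant. Put $\Sigma=|n+q|+|n'+q|\ge\rho$, and let $\Lambda,\Lambda'$ be the balls of radius $\rho/4$ about $n,n'$.

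Lemma~\ref{lem:slow} gives (a) with $\varepsilon=C_k\rho^{-k}$, uniformly on $I$. For $m\in\Lambda$ and $m'\in\Lambda'$,
\[
|m+q|-|m'+q|\in[\rho/2,3\rho/2],\qquad|m+q|+|m'+q|\in[\Sigma/2,3\Sigma/2].
\]
Hence $\rho\Sigma/4\le E_m-E_{m'}\le9\rho\Sigma/4$. Once $\rho^2\ge16\sup|V|$, condition (b) holds with $v=\rho\Sigma/8$ and $v'=3\rho\Sigma$. The bracket in Eq.~\eqref{eq:two} is again at most $C\rho^{2D}$, which proves Eq.~\eqref{eq:locfreq}.

The amplitudes that enter $\Delta_\kappa$ all have $\rho\ge\kappa/2$. The last two paragraphs of the proof of Theorem~\ref{th:lattice} therefore apply with $\omega$ in place of $q$.
\end{proof}

\section{A permanent Kapitza crystal}
\label{sec:kapitza}

Bounded energy does not by itself keep atoms at the potential maxima. We now prove that they stay there.

\subsection{Scientific motivation: lifetime of the inverted state}

The quantum version of Kapitza's effective potential~\cite{kapitza} follows from a high-frequency expansion~\cite{cook,rahav}. Its stationary states have been studied in detail~\cite{golovinski,heliu}, and Kapitza stabilization of condensates has been examined numerically~\cite{martin}. An expansion truncated at any order controls only finite times and misses the resonances with high bands.

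Perturbative stability theorems do not apply directly either, because the Kapitza regime needs a drive amplitude that grows in proportion to the frequency. We therefore need estimates that are uniform in this limit.

\subsection{Bands of the Kapitza lattice}

The lattice of Ref.~\cite{source}, with its wavevector set to one and modulation amplitude $B=b\omega$, is
\begin{equation}
H(t)=p^2-(A+b\omega\cos\omega t)\cos x .
\label{eq:kap}
\end{equation}
Here $\Gamma=\mathbb{Z}$ and $\BZ=[-\frac12,\frac12]$. Let $\Phi(\tau)=e^{ib\sin\tau\cos x}$. This factor leaves the density unchanged and equals $1$ at stroboscopic times. The evolution $\widetilde U(\tau,\sigma)=\Phi(\tau)^{-1}U(\tau,\sigma)\Phi(\sigma)$ is generated by $hK(\tau)$, where
\begin{equation}
K(\tau)=(p-b\sin\tau\sin x)^2-A\cos x .
\end{equation}
The time average of $K$ is the Kapitza Hamiltonian
\begin{equation}
H_K=p^2+\tfrac12b^2\sin^2x-A\cos x .
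\end{equation}
We call a band $\cE(q)$ of $H_K$ isolated if, for every $q$, it is a simple eigenvalue at distance at least $\gamma>0$ from the other eigenvalues.

\begin{theorem}\label{th:kap}
Fix $A$ and $b$, and let $\Pi$ project onto an isolated band of $H_K$. There is a constant $C$ with the following property. If $\psi(0)$ is a normalized state in this band with quasimomentum density at most $\mu$, then for every $\omega>0$
\begin{equation}
\sup_{t\in\mathbb{R}}\big\|(1-\Pi)\Phi(\omega t)^{-1}\psi(t)\big\|^2\le\frac{C\mu}{\omega^2}.
\label{eq:main}
\end{equation}
For $b\ne0$ the order $\omega^{-2}$ cannot be improved.
\end{theorem}

To obtain the crystal, set $b=\sqrt2\,\beta$ and $A=\beta/2$, so that $H_K=p^2+\beta^2\sin^2x-\frac12\beta\cos x$. We use the harmonic approximation theorem~\cite{simon}. As $\beta\to\infty$, it says that the ordered eigenvalues of $H_K/\beta$ converge to those of the oscillators at the two wells. These are $2j+\frac12$ at $x=0$ and $2j+\frac32$ at $x=\pi$, with $j=0,1,\dots$. The convergence is uniform in $q$, since the proof localizes to single wells, where the Bloch phase can be gauged away.

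The three lowest levels thus tend to $\frac12$, $\frac32$ and $\frac52$, and the first two bands are isolated for large $\beta$. Gaussians of width $\beta^{-1/2}$ at $0$ and at $\pi$ solve the corresponding eigenvalue equations of $H_K$ up to errors $O(1)$, while the gaps are of order $\beta$. So the Bloch functions of the first band concentrate at the minima of the time-averaged potential $-A\cos x$, and those of the second band at its maxima. Choosing first $\beta$ and then $\omega$ large in Theorem~\ref{th:kap} gives the following.

\begin{corollary}\label{cor}
For every $\eta>0$ there are $A,b,\omega_0>0$ such that the following holds for every $\omega\ge\omega_0$. An atom prepared in a Wannier state of the second band is, at each time, within distance $\eta$ of a maximum of the time-averaged potential with probability at least $1-\eta$. The same holds for the first band and the minima.
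\end{corollary}

The atom may tunnel from one maximum to another, but it remains on the inverted sublattice. If both bands are filled with free fermions, every maximum and every minimum permanently holds a mean number of at least $1-\eta$ atoms. This is the crystal of half the original spacing predicted in Ref.~\cite{source}.

The same crystal exists for hard-core bosons. In any time-dependent external potential, their wave function is $\prod_{i<j}\mathrm{sgn}(x_i-x_j)$ times that of free fermions, so the densities and kinetic energies agree~\cite{girardeau}. (Ref.~\cite{rylands} uses this mapping for kicked gases.) Fill the Wannier states of both bands in any number of cells. Corollary~\ref{cor} and Eq.~\eqref{eq:packet} apply to each orbital with the same constants. This strongly interacting Kapitza crystal therefore has permanent order and bounded energy per atom, uniformly in the atom number.

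\subsection{Deriving the all-time stability bound}

\begin{proof}[Proof of Theorem~\ref{th:kap}]
Since $\mu\ge1$, we may assume that $\omega$ is large. All constants below are independent of $\omega$ and $q$. Put $N=\lceil\omega^{1/4}\rceil$ and $M=20N$, and let $P_R$ project onto $|n|\le R$.

\emph{Step 1: slow spreading at low momentum.} We claim that
\begin{equation}
|\langle e_m,U(\tau,\sigma)e_n\rangle|\le C_k(1+|\tau-\sigma|)^2\omega^{-k}
\quad\text{if }\min(|m|,|n|)\le5N,\ |m-n|\ge N .
\label{eq:low}
\end{equation}
We use the submultiplicative norm $\tn{Q}=\sum_le^{|l|}\sup_n|Q_{n+l,n}|$. Let $\widetilde U_M$ be generated by $hP_MKP_M$. The matrix $K$ only couples sites with $|n-n'|\le2$, and $\tn{P_MKP_M}\le CN^2$.

Because $hN^2\to0$, the Dyson series shows that $\widetilde U_M(\tau,0)^{\pm1}$ is bounded in this norm for $0\le\tau\le2\pi$. It also gives, in the same norm,
\[
\widetilde U_M(2\pi,0)=1-2\pi ihP_MH_KP_M+O(h^2N^4).
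\]
The logarithmic series then gives $\widetilde U_M(2\pi,0)=e^{-2\pi ihH_{\rm eff}}$, with $H_{\rm eff}$ Hermitian and
\[
\tn{H_{\rm eff}-P_MH_KP_M}\le ChN^4\le C .
\]
Thus $H_{\rm eff}=E+W_{\rm eff}$ on the sites $|n|\le M$, where $W_{\rm eff}$ is static and each $\|W_{\rm eff}\|_s$ is bounded uniformly in $\omega$.

Apply Lemma~\ref{lem:slow} to $H_{\rm eff}$, with kinetic coefficient $1$. The propagator $\widetilde U_M(\tau,\sigma)$ is a power of $\widetilde U_M(2\pi,0)$ between two factors bounded in $\tn{\cdot}$. It therefore obeys Eq.~\eqref{eq:slow} for all $r\ge1$, uniformly in $\omega$.

In particular, a state starting in $|n|\le10N$ has amplitude at most $C_k(1+|\tau-\sigma|)N^{-k}$ on the sites $|n|>M-2$. Only these sites are affected by the truncation, and the omitted matrix elements are $O(N^2)$. Duhamel's formula gives
\[
\|(\widetilde U-\widetilde U_M)(\tau,\sigma)P_{10N}\|\le C_k(1+|\tau-\sigma|)^2N^{-k}.
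\]
Finally, $\tn{\Phi^{\pm1}}\le C$, so dropping the entries of $\Phi^{\pm1}$ with range above $N/3$ costs $O(e^{-N/3})$. These bounds prove Eq.~\eqref{eq:low} for $|n|\le5N$. The case $|m|\le5N$ follows by taking adjoints.

\emph{Step 2: permanent confinement.} We claim that $\Delta(q)=\sup_\tau\|(1-P_{5N})U(\tau,0)P_N\|$ satisfies
\begin{equation}
\int_\BZ\Delta^2\,dq\le C_k\omega^{-k}.
\label{eq:conf}
\end{equation}
Since $\Delta\le1$, it suffices to bound the sum of $\int a_{nn'}dq$ over $|n'|\le N$ and $|n|>5N$. Here $W=-(hA+b\cos\tau)\cos x$, whose norms are bounded uniformly in $\omega$. Put $n_*=\lceil8\omega^\nu\rceil$. By Eq.~\eqref{eq:uniform}, the terms with $|n|>n_*$ sum to $O(\omega^{-k})$ for every $k$.

For $5N<n\le n_*$, apply Lemma~\ref{lem:two} with
\[
\lambda=q,\qquad\Lambda=[4N,2n_*],\qquad\Lambda'=[-2N,2N].
\]
As $W$ only couples neighboring sites, condition (a) involves just the amplitudes at $4N-1$ and $2n_*+1$ for $\Lambda$, and at $\pm(2N+1)$ for $\Lambda'$. Lemma~\ref{lem:slow} with $r=n_*$ bounds the amplitude at $2n_*+1$, and Eq.~\eqref{eq:low} bounds the other three. So (a) holds with $\varepsilon=C_k\omega^{-k}$.

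Condition (b) holds with $v=4hN$ and $v'=8hn_*$. The bracket in Eq.~\eqref{eq:two} and the number of pairs $(n,n')$ are both bounded by fixed powers of $\omega$. Negative $n$ is treated in the same way with $\lambda=-q$. This proves Eq.~\eqref{eq:conf}.

\emph{Step 3: conservation of the band.} For $|\tau-\sigma|\le2\pi$, the identity
\[
\widetilde U(\tau,\sigma)u=u-ih\int_\sigma^\tau\widetilde U(\tau,s)K(s)u\,ds,
\]
used once and then twice, gives
\begin{align}
\|(\widetilde U(\tau,\sigma)-1)u\|&\le Ch\,\|(1+p^2)u\|,\label{eq:d1}\\
\|(F-1+2\pi ihH_K)u\|&\le Ch^2\|(1+p^2)^2u\| .\label{eq:d2}
\end{align}
Let $\varphi$ be the normalized Bloch function of the band at quasimomentum $q$. Its eigenvalue equation gives $\|(1+p^2)^k\varphi\|\le C_k$. With $z=1-2\pi ih\cE$, Eq.~\eqref{eq:d2} gives $\|(F-z)\varphi\|\le Ch^2$. Since $F$ is unitary, $\varphi_j=F^j\varphi$ obeys the same bound for every integer $j$.

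Put $u=P_{5N}\varphi_j$ and $\zeta=\|(H_K-\cE)u\|$. The discarded part has norm
\[
y=\|\varphi_j-u\|\le\Delta+\|(1-P_N)\varphi\|\le\Delta+Ch^2 .
\]
Hence $\|(F-z)u\|\le C(h^2+y)$, and Eq.~\eqref{eq:d2} applied to $u$ yields
\[
\zeta\le Ch+C\omega y+Ch\|(1+p^2)^2u\| .
\]
The vector $w=(1-\Pi)u$ has $\|w\|\le\zeta/\gamma$ and $\|(H_K-\cE)w\|=\zeta$, so $\|(1+p^2)w\|\le C\zeta$. Writing $u=P_{5N}\Pi u+P_{5N}w$, we get
\[
\|(1+p^2)u\|\le C(1+\zeta),\qquad\|(1+p^2)^2u\|\le C(1+N^2\zeta).
\]
Because $hN^2\to0$, the term $ChN^2\zeta$ can be absorbed on the left. This leaves $\zeta\le C(h+\omega\Delta)$, uniformly in $j$.

Any time can be written as $\tau=2\pi j+\tau'$ with $0\le\tau'<2\pi$. By Eq.~\eqref{eq:d1},
\[
\widetilde U(\tau,0)\varphi=\widetilde U(\tau',0)\varphi_j=u+O\big(h(1+\zeta)+y\big).
\]
Therefore
\[
\sup_\tau\|(1-\Pi)\widetilde U(\tau,0)\varphi\|\le C\big(h+\omega\Delta(q)\big).
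\]
Squaring, integrating against the quasimomentum density and using Eq.~\eqref{eq:conf} with $k=4$ proves Eq.~\eqref{eq:main}.

\emph{Step 4: optimality.} Let $T=p\sin x+\sin x\,p$. Since $\int_0^\pi K\,d\tau=\pi H_K-2bT$, the expansion used for Eq.~\eqref{eq:d2} gives
\[
(1-\Pi)\widetilde U(\pi,0)\varphi=2ibh(1-\Pi)T\varphi+O(h^2).
\]
If the leading term vanished, $\varphi$ would be an eigenfunction of $T$ with a real eigenvalue. That would imply $\partial_x(\sin x\,|\varphi|^2)=0$, and hence $\varphi=0$. So for $b\neq0$ the loss is already of order $\omega^{-2}$ after half a period.
\end{proof}

\section{Conclusion}

We have shown that atoms in a smooth driven lattice absorb only a bounded amount of energy at every amplitude and frequency, and that finite interacting samples do so at almost every frequency. The Kapitza crystal is permanent at every sufficiently high frequency, both for free atoms and for hard-core bosons. Within these models the dense resonances with higher bands do not limit its lifetime.

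Several limits remain. The constants have not been optimized, so we give no numerical frequency threshold for a particular experiment. The proofs use smoothness and exact periodicity, and do not cover kicks, tilts, noise or true quasicrystals. For interactions of finite strength we have bounded the energy of finite samples only. Whether such interactions destroy the Kapitza crystal in the thermodynamic limit, and how quickly, is still open.

\begin{thebibliography}{99}
\bibitem{source} S. V. Rajagopal, K. M. Fujiwara, R. Senaratne, K. Singh, Z. A. Geiger and D. M. Weld, \emph{Quantum emulation of extreme non-equilibrium phenomena with trapped atoms}, arXiv:1705.04309 (2017).
\bibitem{hkk} D. W. Hone, R. Ketzmerick and W. Kohn, Phys. Rev. A \textbf{56}, 4045 (1997).
\bibitem{diermann} O. R. Diermann and M. Holthaus, arXiv:2611.39924 (2026).
\bibitem{singh} K. Singh \emph{et al.}, Phys. Rev. X \textbf{9}, 041021 (2019).
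\bibitem{howland} J. S. Howland, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{50}, 309 and 325 (1989).
\bibitem{bourgain1} J. Bourgain, Commun. Math. Phys. \textbf{204}, 207 (1999).
\bibitem{bourgain2} J. Bourgain, J. Anal. Math. \textbf{77}, 315 (1999).
\bibitem{wanglog} W.-M. Wang, arXiv:0805.3771 (2008).
\bibitem{delort} J.-M. Delort, Int. Math. Res. Not. \textbf{2010}, 2305 (2010).
\bibitem{berti} M. Berti and A. Maspero, J. Differential Equations \textbf{267}, 1167 (2019).
\bibitem{wuxue} Y. Wu and H. Xue, arXiv:2611.22340 (2026).
\bibitem{bellissard} J. Bellissard, in \emph{Trends and Developments in the Eighties} (World Scientific, 1985).
\bibitem{duclos} P. Duclos and P. \v{S}\v{t}ov\'{\i}\v{c}ek, Commun. Math. Phys. \textbf{177}, 327 (1996).
\bibitem{bambusi} D. Bambusi and S. Graffi, Commun. Math. Phys. \textbf{219}, 465 (2001).
\bibitem{eliasson} L. H. Eliasson and S. B. Kuksin, Commun. Math. Phys. \textbf{286}, 125 (2009).
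\bibitem{wangbdd} W.-M. Wang, arXiv:0805.3767 (2008).
\bibitem{sagiv} A. Sagiv and M. I. Weinstein, arXiv:2304.10685 (2023).
\bibitem{shiwen} Y. Shi and L. Wen, arXiv:2611.18320 (2026).
\bibitem{wegner} F. Wegner, Z. Phys. B \textbf{44}, 9 (1981).
\bibitem{dreifus} H. von Dreifus and A. Klein, Commun. Math. Phys. \textbf{124}, 285 (1989).
\bibitem{germinet} F. Germinet and A. Klein, Duke Math. J. \textbf{124}, 309 (2004).
\bibitem{kato} T. Kato, \emph{Perturbation Theory for Linear Operators} (Springer, 1976), Chapter II.
\bibitem{enss} V. Enss and K. Veseli\'c, Ann. Inst. H. Poincar\'e A \textbf{39}, 159 (1983).
\bibitem{dalessio} L. D'Alessio and M. Rigol, Phys. Rev. X \textbf{4}, 041048 (2014).
\bibitem{mori} T. Mori, T. Kuwahara and K. Saito, Phys. Rev. Lett. \textbf{116}, 120401 (2016).
\bibitem{abanin} D. Abanin, W. De Roeck, W. W. Ho and F. Huveneers, Commun. Math. Phys. \textbf{354}, 809 (2017).
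\bibitem{kapitza} P. L. Kapitza, Zh. Eksp. Teor. Fiz. \textbf{21}, 588 (1951).
\bibitem{cook} R. J. Cook, D. G. Shankland and A. L. Wells, Phys. Rev. A \textbf{31}, 564 (1985).
\bibitem{rahav} S. Rahav, I. Gilary and S. Fishman, Phys. Rev. A \textbf{68}, 013820 (2003).
\bibitem{golovinski} P. A. Golovinski and V. A. Dubinkin, arXiv:2102.12711 (2021).
\bibitem{heliu} W. He and C.-Y. Liu, arXiv:2208.02488 (2022).
\bibitem{martin} J. Martin, B. Georgeot, D. Gu\'ery-Odelin and D. L. Shepelyansky, arXiv:1709.07792 (2017).
\bibitem{simon} B. Simon, Ann. Inst. H. Poincar\'e A \textbf{38}, 295 (1983).
\bibitem{girardeau} M. Girardeau, J. Math. Phys. \textbf{1}, 516 (1960); M. D. Girardeau and E. M. Wright, Phys. Rev. Lett. \textbf{84}, 5691 (2000).
\bibitem{rylands} C. Rylands, E. B. Rozenbaum, V. Galitski and R. Konik, Phys. Rev. Lett. \textbf{124}, 155302 (2020).
\end{thebibliography}

\end{document}
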